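# The complexity of recognizing quasipositive braids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, for any fixed $n$ and $k$, one can decide in polynomial time whether a braid with $n$ strings is a product of $k$ conjugates of standard generators. When only $n$ is fixed, the problem is in NP. The first statement is a special case of a general theorem: any fixed system of equations with parameters in a braid group can be solved in polynomial time, and its solvable instances have solutions of length linear in the parameters. The proofs use curve graphs instead of Garside theory.

## 1. Introduction and statement of main results

Let $\mathrm{Br}_n$ be the braid group with standard generators $\sigma_1,\dots,\sigma_{n-1}$, and let $|X|$ denote word length. A braid $X$ is *quasipositive* if it is a product of conjugates of the $\sigma_i$. The number of factors is then the *algebraic length* (exponent sum) $e(X)$. Such braids are cut out by complex algebraic curves [26], and recognizing them is a basic step in the study of real pseudoholomorphic curves [19].

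Orevkov solved the recognition problem in three cases: for $n=3$ [20], for $e(X)=2$ [21], and for $n=4$, $e(X)=3$ [22]. In each case there is an algorithm which is polynomial when $e(X)$ is fixed [20, 22]. The general problem is listed as open in [11]. Here we bound its complexity for every $n$.

Consider a finite system of equations $w_i=1$, where the $w_i$ are words in *unknowns* and *parameters*. Its *size* $N$ is the total length of the $w_i$, a parameter being counted as one letter. An *instance* assigns a braid word to each parameter. Let $L$ be one plus the total length of these words.

**Theorem 1.1.** *For every $n$ there are a computable function $C=C(N)$ and an algorithm with the following properties. If an instance of a system of size $N$ has a solution in $\mathrm{Br}_n$, then it has one in which every unknown has length at most $CL$. The algorithm finds such a solution, or reports that there is none, in time $CL^C$.*

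All the $\sigma_i$ are conjugate, so we may apply this to the equation $X=x_1^{-1}\sigma_1x_1\cdots x_k^{-1}\sigma_1x_k$.

**Corollary 1.2.** *For any fixed $n$ and $k$, quasipositivity of $n$-braids $X$ with $e(X)=k$ is decidable in polynomial time. If $X$ is quasipositive, the algorithm finds a factorization whose conjugators have length $O(|X|)$.*

The same holds for products of $k$ conjugates of arbitrary given braids, and for products of $k$ commutators. In our second theorem the algebraic length is not fixed. Call a system *quadratic* if every unknown occurs exactly twice, with opposite exponents.

**Theorem 1.3.** *For every $n$, solvability of quadratic systems in $\mathrm{Br}_n$, with the system as part of the input, is in NP. In particular, the quasipositivity problem in $\mathrm{Br}_n$ is in NP.*

**Remark 1.4.** For the conjugacy equation, the linear bound is due to Masur–Minsky [15] and Tao [27]. For quadratic equations in free and hyperbolic groups, polynomial algorithms for a fixed number of unknowns were given in [18, 10], and NP-completeness was proved in [12, 13] (without torsion). Polynomial algorithms in curve graphs were developed in [3].

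**Remark 1.5.** We make no claim about the dependence on $n$. Our exponents are very large, so the algorithms of [20–22] remain the practical ones.

Both theorems are proved by induction on the number of strings. In Section 3 we list, in polynomial time, all braids lying "between" two given ones. In Section 4 we lift a solution to a group acting on a tree. In Section 5 we rebuild it there from a bounded number of pieces of the parameters. In Section 6 the remaining unknowns are transferred to braid groups with fewer strings. Theorem 1.3 is proved in Section 7.

Several ideas are borrowed. Cylinders and slices are due to Rips and Sela [25], and were constructed in curve graphs in [5, 24]. We need a version inside the group, which we obtain from an exponential decay estimate in the spirit of [17]. The treatment of torsion follows Dahmani and Guirardel [6]. Lemma 5.2 is a variant of Bulitko's periodicity lemma [4], and Lemma 7.2 uses stabilization of coverings as in [7].

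## 2. Braid groups and curve graphs

### 2.1. Notation and some definitions

Fix $m\ge3$. We view $G=\mathrm{Br}_m$ as the mapping class group of a disk $S$ with $m$ punctures on a line. Let $P_m$ be the pure braid group, $\Delta^2$ the full twist, and $\bar G=G/\langle\Delta^2\rangle$. The words "bounded" and "near", and the symbol $O(\cdot)$, refer to constants depending only on $m$ and on the constants named in the current statement.

Curves are essential and non-peripheral. A curve is *round* if it is a circle around an interval of punctures. Let $\mathcal R$ be the set of round curves, and fix $o\in\mathcal R$. A curve $c$ is *round in* $g$ if $g^{-1}c\in\mathcal R$.

Split an interval $B$ of punctures into nonempty intervals $B_1,\dots,B_k$, $k\ge2$. Replacing the $i$-th string by $|B_i|$ parallel strings, and adding straight strings outside $B$, defines a homomorphism $\phi:P_k\to P_m$. We call it a *cabling*, and a *proper* one if $k<m$. The round curve around an interval $I$ is *compatible* with $\phi$ if $I\supset B$, or $I\cap B=\varnothing$, or $I\subset B_i$ for some $i$. Every proper cabling has a compatible curve.

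The pure braids fixing a nonempty round multicurve form the direct product of the images of proper cablings, one for each complementary region. These cablings are compatible with all curves of the multicurve, and the coordinates are obtained by deleting strings (see [9]). An *elementary word* is a word in the $\sigma_i^{\pm1}$ and in *terms* $\phi(y)^{\pm1}$, where $\phi$ is a proper cabling and $y$ is an unknown.

A *domain* $W$ is $S$ or an essential subsurface other than a pair of pants; non-peripheral annuli are included. We denote its curve graph by $\mathcal C(W)$ and the subsurface projection by $\pi_W$ [15]. For $m=3$, the graph $\mathcal C=\mathcal C(S)$ is the Farey graph. A curve *cuts* $W$ if its projection is nonempty, and *misses* $W$ otherwise.

For $g,h\in\bar G$ put $\pi_W(g)=\pi_W(g\mathcal R)$. Let $d_W(g,h)$ be the diameter of $\pi_W(g)\cup\pi_W(h)$, and let $[g,h]_W$ be a geodesic joining these sets. We write $d(g,h)$ for the distance from $go$ to $ho$ in $\mathcal C$, $[g,h]$ for a geodesic between them, and $(g|h)_p$ for the Gromov product of $d$.

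For finite $F\subset\bar G$, the set $\mathrm{Hull}_K(F)$ consists of all $p$ such that, for every $W$, the projection $\pi_W(p)$ is within $K$ of $[g,h]_W$ for some $g,h\in F$. By hyperbolicity, the hull of a subset of a hull lies in the original hull with a larger constant.

Suppose that some elements of $G$ or $\bar G$ are attached to each tuple of words. They are *tame* with respect to the tuple if a polynomial algorithm, given a tuple of total length less than $L$, prints a list of words of length $O(L)$ in which all these elements are represented. The list may contain other words as well. Tameness is transitive. It is preserved by bounded products, inversion, bounded changes, cabling, and deletion of strings.

### 2.2. Some known facts

The following statements hold for a suitable constant $K_0$.

**(F1)** [14, 15] The graphs $\mathcal C(W)$ are uniformly hyperbolic, and $d_W(g,h)\le K_0(|g^{-1}h|+1)$. Disjoint curves cutting $W$ have projections within $K_0$.

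**(F2)** (Bounded geodesic image theorem [15] and Behrstock's inequality [1].) If $W'\ne S$, $d_{W'}(g,h)>K_0$, and $\partial W'$ cuts $W$, then $[g,h]_W$ passes within $K_0$ of $\pi_W(\partial W')$.

**(F3)** [15] If $d_W(g,h)\le K$ for all $W$, then $g^{-1}h$ has bounded length in $\bar G$.

**(F4)** [2] For every multicurve $M$ and every $g$, there is $p$ in which $M$ is round and such that $d_W(p,g)\le K_0$ for all $W$ missed by $M$. We call $p$ a *gate* of $g$ at $M$.

**(F5)** (Tight geodesics [15], [29; Lemma 4.1].) Any two curves are joined by a geodesic with the following property. If its vertex $c$ cuts $W\ne S$, then one of its ends cuts $W$ and projects within $K_0$ of $\pi_W(c)$.

**(F6)** [29; Theorem 1.5] For every $K$, any sufficiently large set of curves contains three curves whose projections to some domain are pairwise more than $K$ apart.

**(F7)** [8] For every $k$ there are $K$ and a map $F\mapsto\mathrm{bar}(F)\in\mathrm{Hull}_K(F)$, defined on subsets of $\bar G$ with at most $k$ elements, which is equivariant up to a bounded error in the word metric.

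**(F8)** [16; Theorems 5.5 and 6.1] Consider a splitting sequence of birecurrent generic train tracks whose vertex cycles fill. The sets of vertex cycles form a uniform quasigeodesic in the marking graph, and they project to a uniform unparametrized quasigeodesic in each $\mathcal C(W)$.

### 2.3. Corners and loops

We call $p\in\bar G$ a *$K$-corner* of $(x,y)$ if $(x|y)_p\le K$ and $\min\{d_W(p,x),d_W(p,y)\}\le K$ for all $W\ne S$. Corners lie in a hull of $\{x,y\}$.

**Lemma 2.1.** *There is $K_1$ such that any $x,y$ are joined by a sequence of $K_1$-corners $x=p_0,\dots,p_r=y$ in which $p_i$ and $p_{i+1}$ have a common round curve $c_i$, and $c_0,\dots,c_{r-1}$ is a geodesic from $xo$ to $yo$.*

*Proof.* Take the geodesic of (F5). For $0<i<r$, let $p_i$ be a gate of $x$ at $\{c_{i-1},c_i\}$. If both curves miss $W$, apply (F4); otherwise apply (F5). For $m=3$, take any $p_i$ in which both curves are round; every domain is then cut by one of them. ∎

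**Lemma 2.2.** *A set of $K$-corners of $(x,y)$ of $d$-diameter at most $K$ has bounded cardinality.*

*Proof.* The curves of the sets $p\mathcal R$ project into two bounded sets in each $\mathcal C(W)$. Their number is bounded by (F6). Since $\mathcal R$ fills, the restriction of $p$ to $\mathcal R$ determines $p$ up to a bounded number of choices. ∎

**Lemma 2.3.** *For every $K$ there are $K'$ and $\ell'$ such that, if $p$ is a $K$-corner of $(x,y)$ and $(x|u)_p,(y|w)_p\ge\ell'$, then $p$ is a $K'$-corner of $(u,w)$.*

*Proof.* For large $\ell'$, hyperbolicity bounds $(u|w)_p$ in terms of $K$. Suppose that $d_W(p,u)$ and $d_W(p,w)$ both exceed $K_0$. By (F2), $\partial W$ is near both $[p,u]$ and $[p,w]$, hence near $p$. The geodesics $[x,u]$ and $[y,w]$ stay at distance at least $\ell'$ from $p$. So $d_W(x,u),d_W(y,w)\le K_0$ by (F2), and the claim follows. ∎

**Lemma 2.4.** *There is a finite set of curves $\mathcal F$ such that every loop of length $r$ in $\mathcal C$ is filled by a polygonal disk of size $O(r)$ in which the vertices of each face lie in a translate of $\mathcal F$.*

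*Proof.* For $m\ge5$ this is Webb's linear combinatorial isoperimetric inequality for the curve complex [31; Theorem 4.1]. For $m\le4$, hyperbolicity and cutting along shortcuts reduce the claim to isometrically embedded loops of bounded length. In the Farey graph these are triangles.

For $m=4$ there are no triangles, and two curves have at most one common neighbour. So the vertices of such a loop which miss a given $W\ne S$ are consecutive. The other vertices form a path, whose projection is bounded by (F1). Bounded projections imply bounded intersection numbers [30]. Hence the loops lie in finitely many orbits. ∎

## 3. Enumeration of hulls

**Lemma 3.1.** *For some $K$, any $x,y$ are joined by a path in $\mathrm{Hull}_K(x,y)$ whose steps have bounded word length and whose vertices are tame with respect to $(x,y)$.*

*Proof.* We may assume $x=1$. Let $D$ be a large constant, and let $b$ be a fixed sufficiently high power of a pseudo-Anosov element. The points $yb$ and $yb^{-1}$ are equidistant from $y$ and very far from each other. So one of them, say $yb$, is farther than $D$ from $[1,y]$. The algorithm tries both. Put $c=ybo$.

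There are finitely many birecurrent generic tracks such that every curve is carried with positive weights by one of them [23]. The generators act on the weights by fixed piecewise linear maps, so the weights of $c$ are computable in polynomial time. Split along large branches as the weights prescribe, for as long as the vertex cycles fill.

The resulting tracks are birecurrent and lie in finitely many orbits. We write them as translates of fixed representatives by elements $1=p_0,\dots,p_r=q$, where each $p_i^{-1}p_{i+1}$ is read from a finite table. The next track carries $c$ and does not fill, so $d(q,yb)$ is bounded. By (F8), the $p_i$ form a quasigeodesic lying in a hull of $\{1,q\}$. These constants do not depend on $D$.

Let $k$ be the first index with $d(p_k,yb)\le D/2$, and let $i\le k$. If $W=S$ or $d_W(q,yb)\le K_0$, then $\pi_W(q)$ is near $\pi_W(y)$, so $\pi_W(p_i)$ is near $[1,y]_W$. Otherwise $\partial W$ is near $[q,yb]$, hence far from $[1,p_i]$, and $d_W(1,p_i)\le K_0$. Thus $p_i$ lies in a hull of $\{1,y\}$.

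The geodesics $[1,y]$ and $[p_k,yb]$ are far apart. By (F2), for every $W\ne S$ either $d_W(1,y)\le K_0$ or $d_W(p_k,yb)\le K_0$. In both cases $d_W(p_k,y)$ is bounded, and so is $d(p_k,y)$. By (F3), $p_k$ is near $y$ in the word metric. Hence $k=O(|y|+1)$, and it suffices to perform that many splittings. ∎

**Lemma 3.2.** *If $c$ is round in $q$, then the gates of $y$ at $c$ are tame with respect to $(q,y)$.*

*Proof.* Let $T$ be the Dehn twist about $c$, and let $A$ be the annulus around $c$. Put $y'=T^\nu y$ for a large constant $\nu$. The path of Lemma 3.1 from $y$ to $y'$ has a vertex $p$ with $d_A(p,y)>K_0$ and $d_A(p,y')>K_0$.

If $c$ misses $W$, then $d_W(y,y')$ is bounded, hence so is $d_W(p,y)$. If $c$ cuts $W$, then both $[p,y]_W$ and $[p,y']_W$ pass near $\pi_W(c)$ by (F2). Since $\pi_W(p)$ is near $[y,y']_W$, it is near $\pi_W(c)$. By (F3), $p$ is near every gate. ∎

**Proposition 3.3.** *For every $K$, the elements of $\mathrm{Hull}_K(x,y)$ are tame with respect to $(x,y)$.*

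*Proof.* We use induction on $m$. For $m=2$ the group $\bar G$ is finite. Let $p\in\mathrm{Hull}_K(x,y)$.

*Case 1: $p$ has a common round curve $c$ with a tame element.* Gates $x',y'$ of $x,y$ at $c$ are tame by Lemma 3.2. After bounded changes of $y'$ and $p$, the elements $x'^{-1}y'$ and $x'^{-1}p$ are pure and fix the round curve $c_0=x'^{-1}c$. Write their lifts as $\phi_1(h_1)\phi_2(h_2)$ and $\phi_1(k_1)\phi_2(k_2)$, where the cablings correspond to the two sides of $c_0$. The $h_i$ are tame.

The domains of either side are domains of $S$ missed by $c_0$. So $k_i$ lies, modulo the center, in a hull of $\{1,h_i\}$. By induction, $k_i$ differs from a tame braid $k_i'$ by a power of the full twist. The cabled full twists of the two sides have product $\Delta^2$, and the inner one is the Dehn twist $T$ about $c_0$. Hence
$$x'^{-1}p=\phi_1(k_1')\phi_2(k_2')\,T^j\quad\text{in }\bar G.$$
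In the annulus around $c_0$, both $x'^{-1}p$ and $\phi_1(k_1')\phi_2(k_2')$ project within $O(L)$ of the projection of $1$. So $|j|=O(L)$, and $p$ is tame.

*Case 2: the general case.* The path of Lemma 3.1 has a vertex $q$ with $d(q,p)$ bounded. Lemma 2.1 joins $q$ to $p$ by a bounded number of corners, which lie in a hull of $\{x,y\}$. Apply Case 1 to them one after another. ∎

**Corollary 3.4.** *Every $g\in G$ is the value of an elementary word of length $O(d(1,g)+1)$, for values of the unknowns which are tame with respect to $g$.*

*Proof.* Take tame lifts $1=p_0,\dots,p_r=g$ of the corners of Lemma 2.1. Each $p_i^{-1}p_{i+1}$ takes a round curve to a round curve. So it is a bounded braid times a pure braid fixing a round curve. The latter is a product of two proper cablings. ∎

## 4. Canonical paths

Let $D$ be a large constant. The vertices of the graph $\mathcal K$ are the pairs $(F,\epsilon)$, where $F\subset\bar G$ is nonempty of word diameter at most $D$, and $\epsilon\in\{0,1\}$. We join $(F,0)$ to $(F',1)$ when $d(F,F')\le D$, and we identify $x\in\bar G$ with $(\{x\},0)$. This graph is connected. The group $\bar G$ acts on it without inversions, with finite vertex stabilizers and finitely many orbits of vertices.

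**Proposition 4.1.** *For suitable $D$ and $K$ the following holds. Given $N\ge2$ triples in $\bar G$, one can choose a path $\gamma(x,y)$ in $\mathcal K$ from $x$ to $y$, for all $x,y\in\bar G$, so that:*

*(a) $\gamma(gx,gy)=g\gamma(x,y)$, and $\gamma(y,x)$ is the reverse of $\gamma(x,y)$;*

*(b) $\gamma(x,y)$ has length $O(d(x,y)+1)$, and its vertices are subsets of $\mathrm{Hull}_K(x,y)$;*

*(c) in the triangle of each given triple, one can cancel a common initial segment of the two sides at each vertex so that a loop of length $O(\log N)$ remains.*

*Proof. Step 1: cylinders.* For a small $\varepsilon>0$ and $u\in\bar G$, let $\rho_u(x,y)$ be the infimum of $\sum\exp(-\varepsilon(x_{i-1}|x_i)_u)$ over all chains from $x$ to $y$. This function is equivariant and satisfies the triangle inequality. By [28; Proposition 5.16],
$$\tfrac12\exp(-\varepsilon(x|y)_u)\le\rho_u(x,y)\le\exp(-\varepsilon(x|y)_u).\tag{1}$$

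Lemma 2.3 applied to $K_1$ gives a constant $K_2$, and applied to $K_2$ it gives $K_3$. Let $\ell$ be large compared with all constants so far. A *bracket* of $p$ is a pair $(u,w)$ of which $p$ is a $K_2$-corner, with $d(p,u),d(p,w)\in[\ell,2\ell]$. Put
$$f_{xy}(p)=\sup\min\{\rho_u(x,y),\rho_w(x,y)\},$$
the supremum being taken over all brackets of $p$ (it is $0$ if there are none). For $t\in(\frac14,\frac13)$, let $\mathrm{Cyl}(x,y)=\{p\mid f_{xy}(p)>t\}$.

If $f_{xy}(p)>\frac14$, then some bracket $(u,w)$ lies near $[x,y]$ by (1), with a bound independent of $\ell$. After a possible exchange of $u$ and $w$, the products $(x|u)_p$ and $(y|w)_p$ are at least $\ell$ minus such a bound. So $p$ is a $K_3$-corner of $(x,y)$.

Conversely, let $p$ be a $K_1$-corner with $d(p,x),d(p,y)\ge2\ell$. Take $u,w$ along $[x,y]$, on opposite sides of $p$ and at distance about $3\ell/2$ from it. They form a bracket by Lemma 2.3, and $f_{xy}(p)\ge\frac13$ because $\varepsilon$ is small.

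By Lemmas 2.1 and 2.2, the cylinder $\mathrm{Cyl}(x,y)$ therefore follows $[x,y]$ with bounded gaps, and it has boundedly many points at each distance from $x$. These bounds do not depend on $t$.

*Step 2: the choice of $t$.* Let $(x,y,z)$ be a given triple, in any order, and put $s(p)=d(x,p)$. Suppose that $s(p)=(y|z)_x-j$. Then $(y|z)_u\ge j-2\ell$ for each member $u$ of a bracket of $p$. The triangle inequality for $\rho_u$ and (1) give
$$|f_{xy}(p)-f_{xz}(p)|\le\exp(-\varepsilon(j-2\ell)).$$
This bounds the measure of the set of $t$ for which $p$ belongs to just one of the two cylinders. For each $j$, only boundedly many $p$ can belong to either of them.

Summing over $j\ge R$ and over all triples, we obtain a set of measure $O(N\exp(-\varepsilon R))$. It is less than $\frac1{12}$ for some $R=O(\log N)$. So we can fix $t$ such that, for all the triples,
$$\mathrm{Cyl}(x,y)\text{ and }\mathrm{Cyl}(x,z)\text{ agree on }\{p\mid s(p)\le(y|z)_x-R\}.\tag{2}$$

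*Step 3: slices.* Choose a constant $\lambda$ so large that, for $p,q\in\mathrm{Cyl}(x,y)$ with $d(p,q)>\lambda$, the numbers $s(p)-s(q)$ and $d(y,q)-d(y,p)$ have the same nonzero sign. For $p\in\mathrm{Cyl}(x,y)$ put
$$h_{xy}(p)=\sum_{q\in \mathrm{Cyl}(x,y),\ d(p,q)>\lambda}\operatorname{sign}\,(s(p)-s(q)).$$
Then $h_{yx}=-h_{xy}$. If $s(p')>s(p)+2\lambda$, the contribution of each $q$ to $h_{xy}(p')$ is at least its contribution to $h_{xy}(p)$, with strict inequality for $q=p$. So $h_{xy}(p')>h_{xy}(p)$.

Let $Z_1,\dots,Z_r$ be the level sets of $h_{xy}$ in increasing order, and put $Z_0=\{x\}$, $Z_{r+1}=\{y\}$. By the preceding inequality and Step 1, each $Z_i\cup Z_{i+1}$ has bounded cardinality and bounded $d$-diameter.

By (2), the difference $h_{xy}-h_{xz}$ is constant where $s\le(y|z)_x-R-\lambda$. Hence the sequences for $(x,y)$ and $(x,z)$ have a common initial part, which contains all points with $s<(y|z)_x-R-3\lambda$. We cut this part so that it lies in $\{s\le(y|z)_x-R\}$, or consists of $Z_0$ alone. The same applies at $y$ and at $z$. Since $(y|z)_x+(x|z)_y=d(x,y)$, only $O(R)$ slices of each side lie outside the common parts.

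*Step 4: paths.* In each orbit of subsets of the relevant cardinalities, choose a representative $Z$, with stabilizer $H$. Put $\beta(Z)=H\,\mathrm{bar}(Z)$ and extend equivariantly; for singletons put $\beta(Z)=Z$. By (F7), $\beta(Z)$ has bounded word diameter and lies in a hull of $Z$. Let $\gamma(x,y)$ be the path
$$(\beta(Z_0),0),\ (\beta(Z_0\cup Z_1),1),\ (\beta(Z_1),0),\ \dots,\ (\beta(Z_{r+1}),0).$$
Properties (a)–(c) follow from Step 3. ∎

## 5. Equations in groups acting on trees

Let a group $V$ act on a tree $\mathcal T$ without inversions and with finitely many orbits of vertices. Let $\theta:V\to Q$ be an epimorphism onto a finite group whose kernel $F$ acts freely. Fix a vertex $*$ and put $I(v)=[*,v*]$.

Consider $N$ *triangular* equations $uu'=u''$, in which each symbol is an unknown or a coefficient from $V$. A segment is *basic* if it is an edge, or a translate of a subsegment of $I(a)$ for a coefficient $a$. The *cost* of a segment is the least number of basic segments into which it can be divided. Cost is monotone under inclusion and satisfies the triangle inequality.

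**Proposition 5.1.** *There is a computable function $C$, depending only on the action and on $\theta$, with the following property. For any solution, there is a solution with the same images under $\theta$ in which every $I(v)$ has cost at most $C(N)$.*

Among the solutions with the given images, fix one with the least total length of the $I(v)$. Each equation gives a tripod with ends $*$, $u*$, $u''*$, whose sides are translates of segments $I(v)$. Put $C_0=8\cdot4^{6N}$.

Let $A$ be the axis of a nontrivial element of $F$. Its stabilizer in $F$ is generated by a translation, say of length $p$. A *run* of a segment is its intersection with a translate of $A$. Let $b$ be the maximum of $p$ and of the lengths of the runs of the coefficient segments.

**Lemma 5.2.** *All runs of the segments $I(v)$ have length at most $C_0b$.*

*Proof.* For an oriented translate $A'$ of $A$, let $g_{A'}\in F$ be its positive translation of length $p$. Since $F$ acts freely, distinct translates overlap in length less than $p$.

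A translate meets at most two legs of a tripod in positive length. If it meets two, in lengths $s,s'$ with $\max(s,s')\ge p$, we call $(s,s')$ *special*. Such a translate contains the initial segment of length $p$ of a leg. So there are at most $3N$ special pairs.

Suppose that some run has length $r>C_0b$. By Dirichlet's theorem there is an integer $1\le q\le4^{6N}$ such that, for $\Lambda=r/q$, each member of a special pair is at distance less than $\Lambda/4$ from $\Lambda\mathbb Z$. Note that $\Lambda>8b$. Let $j(s)$ be the integer nearest to $s/\Lambda$. Then
$$j(r)\ge1,\qquad j(s)=0\ \text{ for }s\le2b,\qquad s\ge4p\,j(s).$$
Moreover, $j(s+s')=j(s)+j(s')$ whenever a translate meets two legs in lengths $s,s'$.

For vertices $x,y$, let $c(x,y)$ be the product of the elements $g_{A'}^{-j(s)}$ over the runs of $[x,y]$, in their order of occurrence. Here $s$ is the length of the run $[x,y]\cap A'$, and $A'$ is oriented from $x$ to $y$. The function $c$ is equivariant under conjugation, and $c(y,x)=c(x,y)^{-1}$. If $[x,y]$ is a side of one of our tripods, with center $\mu$, then additivity of $j$ gives $c(x,y)=c(x,\mu)c(\mu,y)$.

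Hence the elements $v'=c(*,v*)\,v$ satisfy the equations. They have the same images under $\theta$, and the coefficients are unchanged. In each run with $j(s)\ge1$, choose a subsegment of length $p\,j(s)$ which overlaps no other run of this kind. Removing these subsegments from $I(v)$ and translating the remaining pieces gives a path from $*$ to $v'*$. This contradicts minimality. ∎

**Lemma 5.3.** *Let $J$ be a subsegment of a side, of cost greater than $2C_0$. Then a segment contains at most $2|Q|(2C_0+1)$ translates of $J$ passing through a given vertex.*

*Proof.* Suppose that $J$ and $gJ$, with $1\ne g\in F$, lie in one segment with the same orientation and are shifted by $s\le|J|$. Then $J$ lies on the axis $A$ of $g$, and $s\ge p$. By Lemma 5.2, $|J|\le C_0b$.

If $b\ge2p$, every subsegment of $A$ of length at most $b-p$ is basic, so $J$ has cost at most $2C_0$. Hence $b<2p$, and $s>|J|/2C_0$. It remains to sort the translates by orientation and by cosets of $F$. ∎

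*Proof of Proposition 5.1. Step 1: markers.* Put $C_1=2C_0+1$. On each leg of cost greater than $C_1$, take the longest segment of cost at most $C_1$ which starts at the center. We call it a *marker*. There are at most $3N$ markers, and each has cost exactly $C_1$.

The *cut points* of a segment are its ends and the ends of all translates of markers contained in it. A coefficient segment is basic, so its only cut points are its ends.

For an end $x$ of a tripod, let $x^*$ be the outer end of the marker on its leg; if there is no marker, let $x^*=x$. A translate of a marker which lies in a side and has an end in $[x,x^*)$ cannot pass the center, since its cost would exceed $C_1$. So the two sides at $x$ have the same cut points in $[x,x^*]$, and $x^*$ is one of them.

The middle part $[x^*,y^*]$ of a side is divided into at most $2C_1$ basic segments. A translate of a marker which meets it contains a division point. By Lemma 5.3, the number of cut points in the middle part is bounded by a computable function of $N$.

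*Step 2: a finite model.* Let $Y$ be a connected graph with an action of $Q$ and a base vertex $y_0$. Define $V(Y)$ to be the group of pairs $(q,\alpha)$, where $\alpha$ is a homotopy class of paths from $y_0$ to $qy_0$, with product $(q,\alpha)(q',\alpha')=(qq',\alpha\cdot q\alpha')$. Then $V=V(Y)$ for $Y=\mathcal T/F$, and this graph has finitely many vertices.

Let $Y^+$ have the same vertices as $Y$, and one edge for each nonconstant reduced path in $Y$. The *type* of an oriented edge of $Y^+$ consists of its ends and its stabilizer in $Q\times\mathbb Z/2$, where $\mathbb Z/2$ acts by reversal. There are finitely many types. Fix one *standard* edge of each type, independently of the system.

Subdivision at the cut points lifts every $v$ to $v^+\in V(Y^+)$. By Step 1, the equations lift to
$$u^+u'^+=k\,r\,k^{-1}u''^+.\tag{3}$$
Here $r$ is the loop formed by the three middle parts, joined to $y_0$ by a standard edge if necessary. It becomes trivial in $V$. Its length and the costs of its edges are computably bounded.

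Let $Y'\subset Y^+$ consist of the $Q$-orbits of the standard edges, of the edges of the loops $r$, and of the edges of the coefficients. Sending each remaining orbit to the standard orbit of the same type gives an equivariant retraction $Y^+\to Y'$. So (3), with the $k$ as additional unknowns, has a solution in $V(Y')$ with the prescribed images in $Q$.

The group $V(Y')$ is finitely generated and virtually free. Dahmani and Guirardel [6] give an algorithm which, from a presentation of a virtually free group, decides solvability of systems with rational constraints. Prescribed images in $Q$ are such constraints. For given $N$, the graph $Y'$ and the system belong to a finite computable list. Hence there is a solution whose paths have computably bounded length. Its image in $V$ is the required solution. ∎

## 6. Proof of Theorem 1.1

### 6.1. Systems of bounded rank

For the induction we need more general systems. A *system of rank at most $m$* has unknowns $y\in P_k$ and parameters $a\in\mathrm{Br}_k$, where $2\le k\le m$; we call $k$ their *sort*. Each equation has the form $w=1$ in some $\mathrm{Br}_k$, $k\le m$. Here $w$ is a word in the generators, the parameters of sort $k$, and expressions $\phi(y)^{\pm1}$, where $\phi$ is a cabling into $P_k$, possibly the identity.

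An unknown of sort 2 is just an integer $j$, via $y=\sigma_1^{2j}$. The braid $\Delta^{2j}$ is a product of cablings of this $y$, so we may use it in equations.

**Lemma 6.1.** *Let an elementary word $w$ of length $r$ be equal to $1$ for some values of its unknowns. Then there is a system $E_w$ without parameters, of rank less than $m$ and size $O(r)$, such that:*

*(a) the given values extend to a solution of $E_w$;*

*(b) every solution of $E_w$ satisfies $w=1$, and this is certified by a diagram of size $O(r)$ which can be checked in polynomial time;*

*(c) each occurrence of an unknown in $w$ gives exactly one occurrence in $E_w$, with the same exponent, and each new unknown of sort at least $3$ occurs exactly twice, with opposite exponents.*

*Proof.* Call a word $f_1\cdots f_s$ *tubular* if its permutation is trivial and there are round curves $c_0,\dots,c_s=c_0$ with the following property. Each $f_i$ is either a braid from a fixed finite set with $f_ic_i=c_{i-1}$, or a term whose cabling is compatible with $c_i=c_{i-1}$.

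Such a word is a pure braid fixing $c_0$. It is trivial if and only if its inner and outer braids, obtained by deleting strings, are trivial. Each term becomes a cabling of the same unknown in one of these two braids, and disappears in the other. So a tubular equation is equivalent to two equations of smaller rank. It now suffices to find a van Kampen diagram for $w$ with tubular regions.

Assign to the $i$-th letter of $w$ a round curve $b_i$ which is fixed by it, if it is a generator, or compatible with it, if it is a term. The round curves span a connected subgraph of $\mathcal C$. After inserting $O(r)$ trivial letters, we may assume that cyclically consecutive $b_i$ are adjacent or equal. Let $g_i$ be the value of the $i$-th prefix of $w$. The curves $g_ib_i=g_{i-1}b_i$ form a loop, whose $i$-th edge is round in $g_i$. Fill this loop by a disk as in Lemma 2.4.

For each edge $\epsilon$ of the disk, choose $g_\epsilon\in G$ in which both ends are round, taking $g_i$ for the boundary edges. For each face $f$, choose $g_f$ such that the vertices of $f$ lie in $g_f\mathcal F$.

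If $\epsilon$ is a side of $f$, then $g_\epsilon^{-1}g_f$ takes a pair of curves of $\mathcal F$ to a pair of round curves. So $g_\epsilon^{-1}g_f=ht$, where $t$ belongs to a fixed finite set and $h$ is a pure braid fixing this round pair. Write $h$ as a product of at most three cablings of new unknowns, compatible with both curves. The one exception is a pair of distinct curves for $m=3$. Then $h=\Delta^{2j}$, which is a product of two cablings of one unknown of sort 2, compatible with whichever curve we wish.

Join the center of each face $f$ to the midpoints of its sides $\epsilon$ by arcs, labelled so that they read $ht$ from $\epsilon$ to $f$. Join consecutive boundary midpoints by arcs labelled with the letters of $w$. We obtain a diagram with boundary word $w$ and with one region for each vertex $v$ of the disk.

The word of this region is a product of expressions $h\,(tt'^{-1})\,h'^{-1}$, together with one letter of $w$ if $v$ is on the boundary. It is tubular with respect to the curves $g_\epsilon^{-1}v$. Let $E_w$ consist of the inner and outer equations of all regions. Every interior arc is read twice, in opposite directions, which gives (c). ∎

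### 6.2. The induction

We prove Theorem 1.1 for systems of rank at most $m$. This suffices, because an unknown in $\mathrm{Br}_n$ is a pure unknown times one of $n!$ coset representatives. For $m=2$ we have a linear system over $\mathbb Z$, and the Smith normal form gives the result.

Let $m\ge3$, and let $E$ be a solvable instance of size $N$. We call a number *controlled* if it is bounded by a computable function of $N$. In this subsection, the constants and exponents in the definition of tameness may be controlled.

**Claim.** *There is a solvable system $E'$ of rank less than $m$ and of controlled size, with tame parameters, with the following property. Every solution of $E'$ gives a solution of $E$, by means of words of controlled length in tame braids and cablings of the unknowns of $E'$.*

The Claim implies the theorem. There are at most $CL^C$ candidates for $E'$ and for these words, with $C$ controlled. We solve each candidate by induction, and test the resulting braids in $E$ by the polynomial solution of the word problem. All braids produced have length at most a controlled multiple of $L$.

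*Proof of the Claim. Step 1: passing to a tree.* Call the equations of $E$ in $G$ its *top equations*. Treat the generators and the identity as parameters. Introducing new unknowns in $G$, we make the top equations triangular. Each symbol $u$ is now an unknown in $G$ (possibly required to be pure), a parameter, or a term $\phi(y)$. Let $g_u$ be its value in a solution. Apply Proposition 4.1 to the triples $(1,\bar g_u,\bar g_{u''})$ of the equations $uu'=u''$.

Let $\mathcal T$ be the universal cover of $\mathcal K$, with a vertex $*$ over $1$. Let $V$ be the group of all lifts of elements of $\bar G$, and let $\mathrm{pr}:V\to\bar G$ be the projection. Let $\theta(v)$ be the pair formed by the permutation of $\mathrm{pr}(v)$ and its exponent sum modulo $m(m-1)=e(\Delta^2)$. Since $P_m/\langle\Delta^2\rangle$ is torsion-free, $\ker\theta$ acts freely. So Section 5 applies, with data depending only on $m$.

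The path $\gamma(1,\bar g_u)$ determines a lift $v_u\in V$ of $\bar g_u$. By Proposition 4.1(c), each equation gives
$$v_uv_{u'}=k\,r\,k^{-1}v_{u''},\qquad r\in\ker\mathrm{pr},\tag{4}$$
where $I(r)$ has controlled length. For a term $u$, the segment $I(v_u)$ has bounded length, since $g_u$ fixes a round curve.

Apply Proposition 5.1 to a triangular form of (4). The coefficients are the elements $r$ and the $v_u$ of the parameters and terms. We obtain new elements $v_u$ of controlled cost. As $\theta$ is preserved, $\mathrm{pr}(v_u)$ has a lift to $G$ with the same exponent sum and permutation as $g_u$. These lifts again solve $E$, and we now denote them by $g_u$.

*Step 2: known elements and stable letters.* Fix a subtree $\mathcal T_0\ni*$ containing exactly one vertex $\omega$ from each orbit, and let $H_\omega$ be the finite stabilizers of these vertices. Call an orbit of edges *known* if it meets $\mathcal T_0$ or $I(v_a)$ for a parameter $a$.

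By Bass–Serre theory, $V$ is a multiple HNN extension of the fundamental group $V_1$ of the graph of groups formed by the known orbits. There is one stable letter $t$ for each other orbit, and $[\omega,t\omega']$ is an edge of that orbit for some $\omega,\omega'\in\mathcal T_0$. Its relations have the form $t^{-1}ht=h'$, with $h\in H_\omega$ and $h'\in H_{\omega'}$.

Call *known elements* the elements of the groups $H_\omega$, and the elements $p^{-1}q$ such that $p\omega$ and $q\omega'$ lie on one segment $I(v_a)$. They belong to $V_1$. By Proposition 4.1(b), $\mathrm{pr}(p)$ and $\mathrm{pr}(q)$ lie in a hull of $\{1,\bar a\}$. So the images of known elements are tame, by Proposition 3.3.

Divide each $I(v_u)$ and $I(r)$ into a controlled number of edges and translates of subsegments of the $I(v_a)$. This expresses $v_u$ and $r$ as words of controlled length in known elements and stable letters. For the terms and the elements $r$, we divide into single edges. The images $g$ of their factors, and those of all stable letters, then have bounded $d(1,g)$.

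Replace each known element by a tame lift of its image, and each stable letter $t$ by an unknown $\tau_t\in G$. We obtain words $w_u(\tau)$ and $w_r(\tau)$; for a parameter we take $w_a=a$. Let $\tau^0_t$ be a lift of $\mathrm{pr}(t)$.

*Step 3: the new equations.* Introduce integer unknowns $j_u$ and $j_r$, putting $j_a=0$ for the parameters. For the stable letters $t$ that occur, the loops $r$, the terms $u=\phi(y)$, and the equations (4), consider
$$\tau_t^{-1}\hat h\,\tau_t=\hat h',\qquad w_r(\tau)=\Delta^{2j_r},\qquad\Delta^{2j_u}w_u(\tau)=\phi(y),\tag{5}$$
$$j_u+j_{u'}-j_{u''}+j_r=\eta.\tag{6}$$
Here $\hat h,\hat h'$ are fixed lifts of $\mathrm{pr}(h),\mathrm{pr}(h')$ with equal exponent sums, and
$$m(m-1)\,\eta=e(w_r)+e(w_{u''})-e(w_u)-e(w_{u'}).$$
The total exponent of a stable letter is a homomorphism $V\to\mathbb Z$ which vanishes on $V_1$. So (4) shows that $\eta$ does not depend on $\tau$, and $|\eta|$ is at most a controlled multiple of $L$.

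Our solution satisfies (5) and (6), with $\tau=\tau^0$ and with the $j_u$ defined by $g_u=\Delta^{2j_u}w_u(\tau^0)$. In particular $\eta$ is an integer, and we regard it as a tame parameter of sort 2.

Conversely, take any solution of (5) and (6) in which each $\tau_t$ has the same permutation as $\tau_t^0$. The first equations in (5) give a homomorphism $V\to\bar G$ which sends these $t$ to $\bar\tau_t$, and agrees with $\mathrm{pr}$ on $V_1$ and on the other stable letters. It kills the elements $r$, by the second equations.

By (4), the braids $g'_u=\Delta^{2j_u}w_u(\tau)$ satisfy the top equations modulo the center. By (6), the exponent sums of both sides agree, so the equations hold in $G$. The parameters are unchanged, the terms have the correct values by (5), and the pure unknowns remain pure.

*Step 4: lowering the rank.* By Corollary 3.4, we may replace each $\tau_t$ by an elementary word of bounded length, in new unknowns, which takes the value $\tau_t^0$. This also fixes its permutation. In the same way, we replace each known factor in (5) by an elementary word, and equate its unknowns to tame parameters of smaller sorts.

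Now (5) consists of elementary words of controlled length. Replace each of them by the system of Lemma 6.1. Together with (6) and the equations of $E$ of smaller rank, this gives the required $E'$. The Claim and Theorem 1.1 are proved. ∎

## 7. Proof of Theorem 1.3

In this section the parameters are spelled out in the generators, and the size of a system is its total length. A system of rank at most $m$ is *quadratic* if each unknown of sort at least 3 occurs exactly twice, with opposite exponents. We show by induction on $m$ that solvability of such systems is in NP. Theorem 1.3 then follows by guessing the permutations of the unknowns. For $m=2$ the system is linear over $\mathbb Z$ and can be solved in polynomial time.

Let $m\ge3$. Regard the top equations as polygons, and glue them along the two occurrences of each unknown of sort $m$. We obtain an oriented surface $\Sigma$ whose boundary edges are labelled by generators and terms. The permutations of the labels must form a cocycle, since otherwise there is no solution. Closed components have the trivial solution and are discarded.

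A *model* of $\Sigma$ is a polygonal surface $\Sigma'$ with the same labelled boundary, subject to two conditions:

1. Its interior edges are labelled by elementary words in new unknowns, each of which is used once.
2. The permutations of its labels form a cocycle. Some homeomorphism $\Sigma'\to\Sigma$, equal to the identity on the boundary, makes the two cocycles cohomologous relative to the boundary vertices.

A solution of the face equations of a model defines a homomorphism to $G$ from the fundamental groupoid of $\Sigma$ based at the boundary vertices. By condition 2, it extends to the interior vertices with the prescribed permutations. So it gives a solution of the top equations with the same boundary values.

**Lemma 7.1.** *If the top equations have a solution, then some model of polynomial size has a solution with the same boundary values.*

*Proof.* Divide the polygons into $N$ triangles, padding short ones with trivial letters. The solution assigns elements of $G$ equivariantly to the vertices of the universal cover. Map the edges to the paths of Proposition 4.1. By part (c), this map extends over each triangle minus a central disk of perimeter $O(\log N)$. Let $\Sigma^\circ$ be the complement of these disks.

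The preimage $\Lambda$ of the midpoints of the edges of $\mathcal K$ is a family of disjoint arcs and circles in $\Sigma^\circ$. Each complementary region in the cover is assigned a vertex of $\mathcal K$, and adjacent regions get adjacent vertices. The boundary edges of $\Sigma$ are mapped to paths of bounded length, so there are $O(N\log N)$ arcs.

Erase the circles which bound disks in $\Sigma^\circ$. The other circles form $O(N)$ parallel families. Enclose each family in an annulus, which we call a *tube*. Cutting along the arcs and tubes leaves surfaces of polynomial total complexity. So $\Sigma$ has a cell structure of polynomial size, unchanged on the boundary, with these properties:

- the central disks are faces;
- each tube consists of two boundary loops, one crossing edge, and one face;
- all edges other than the crossing edges meet $\Lambda$ a bounded number of times.

Fix representatives of the orbits of vertices of $\mathcal K$. Assign to each new vertex, equivariantly, an element of $G$ taking a representative to the vertex of its region. At the boundary vertices keep the old elements. This gives every edge a value $g\in G$, and $d(1,g)$ is bounded unless the edge crosses a tube.

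The value $g$ of a crossing edge occurs in just one relation, $g^{-1}hg=h'$. Here $\bar h$ and $\bar h'$ lie in the finite stabilizers of the representatives, and $e(h)=e(h')$. So the relation depends only on the pair $(\bar h,\bar h')$, which ranges over a finite set. Replace $g$ by a fixed solution of this relation with the same permutation.

Now $d(1,g)$ is bounded for all edges, and Corollary 3.4 provides their labels. ∎

**Lemma 7.2.** *Fix a finite group $Q$. Suppose we are given two oriented polygonal surfaces without closed components, with $Q$-valued cocycles and an identification of their labelled boundaries. One can decide in polynomial time whether this identification extends to a homeomorphism which makes the cocycles cohomologous relative to the boundary vertices.*

*Proof.* We may assume that the surfaces are connected and have the same genus. Choose a vertex on each boundary circle $\partial_0,\dots,\partial_s$. Cutting and pasting gives, in polynomial time, a standard system of handles and of arcs from $\partial_0$ to the other circles.

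A cocycle is then a tuple consisting of the holonomies of the handles and of pairs $(\zeta_j,q_j)$, where $\zeta_j$ and $q_j$ are the holonomies of the $j$-th arc and of $\partial_j$. We must decide whether two tuples differ by a change of the standard system. The holonomy group $H$ and the *class* $(H\zeta_j,q_j)$ of each circle are invariants, so we assume that they agree.

A circle can be moved past its neighbour without changing its own pair. Two adjacent circles with equal pairs can be interchanged without changing the tuple, by a half twist followed by a boundary twist. A *block* consists of $|Q|$ adjacent circles with equal pairs. Its total holonomy is trivial. Dragging it along a loop in the rest of the surface therefore multiplies its $\zeta$ by the holonomy of that loop and changes nothing else.

Call a class *large* if it has more than $|Q|^2$ circles. Then $|Q|+1$ of them have equal pairs, and we gather $|Q|$ of these into a block. Because of the spare circle, the rest of the surface still has holonomy group $H$. So the $\zeta$ of the block can be made equal to any element of $H\zeta$.

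It follows that any circle of the class can be interchanged with any circle of the block. Thus all permutations of a large class are realized, and we may forget the numbering within large classes. The other circles, whose number is bounded, keep their order.

As long as some class has more than $|Q|^2$ circles left, split off a block with a standard value of $\zeta$. As long as the genus is at least $2|Q|$, split off a handle with trivial holonomy, by a move involving only $2|Q|$ handles.

Such a handle exists by the pigeonhole argument of [7]. Among $|Q|$ handles with generators $a_i,b_i$, some product of consecutive $a_i$ is a nonseparating simple curve with trivial holonomy. Repeating this, we make $|Q|$ of the $a_i$ trivial. Then some product of the corresponding consecutive $b_i$ is a simple curve with trivial holonomy which meets one of these $a_i$ once.

Each tuple is now a *core* from a finite list, together with a vector $\nu\in\mathbb N^d$ counting trivial handles and standard blocks; here $d$ is bounded. The vector is the same for both tuples. For a given pair of cores, the set of $\nu$ for which the tuples are equivalent is closed under increasing $\nu$. By Dickson's lemma, it is a finite union of translates of $\mathbb N^d$. So the answer can be read from a finite table. ∎

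*End of the proof of Theorem 1.3.* Guess a model of polynomial size and verify it by Lemma 7.2. For each of its faces, guess and verify a diagram as in Lemma 6.1. Let $E'$ consist of the resulting systems and of the original equations of smaller rank.

The system $E'$ has polynomial size and rank less than $m$. It is quadratic by Lemma 6.1(c), because each interior edge of the model is read twice, in opposite directions, and each boundary edge once. If $E'$ is solvable, then so is the original system. If the original system is solvable, then some guess gives a solvable $E'$, by Lemmas 7.1 and 6.1(a). Since the rank is lowered at most $n$ times, the induction gives a certificate of polynomial size.

Finally, a braid word $X$ has $e(X)\le|X|$. So the equation which expresses its quasipositivity is quadratic of size $O(|X|)$. ∎
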